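\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathcal H}
\newcommand{\T}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\dd}{\mathbf d}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\zip}{\operatorname{zip}}

\begin{document}

\title{The poset of hyperbolic structures determines a torsion-free hyperbolic group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The cobounded actions of a group $G$ on hyperbolic spaces, taken up to equivalence, form a poset $\H(G)$. The posets of any two non-elementary hyperbolic groups are known to embed in each other. We prove that $\H(G)$, as an abstract ordered set, is nevertheless a complete invariant of torsion-free hyperbolic groups: two such groups have isomorphic posets only if they are isomorphic. The multiplication of $G$ is read off from actions obtained by folding pairs of rays together, which we recognize in the poset by means of quasi-parabolic actions. We also show that a general type action which dominates an orientable lineal action is the least upper bound of two quasi-parabolic actions. In particular, every acylindrically hyperbolic group has uncountably many quasi-parabolic structures.
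\end{abstract}

\section{Introduction}

A group with some negative curvature usually acts on many hyperbolic spaces, and each action retains only part of its structure. To compare these actions, Abbott--Balasubramanya--Osin \cite{abo} introduced the poset $\H(G)$ of \emph{hyperbolic structures} on $G$. Its elements are the equivalence classes of cobounded actions of $G$ on hyperbolic spaces. One action lies above another if it maps to it by a coarsely equivariant, coarsely Lipschitz map.

The poset has been described for a number of groups without free subgroups, including lamplighter groups, Anosov mapping torus groups and other abelian-by-cyclic groups \cite{wreath,ar,abr}. See the survey \cite{survey}, and \cite{bfz,caplinger} for recent work. Far less is known for acylindrically hyperbolic groups. Abbott--Rasmussen \cite{ar} studied one property of $\H(G)$ that reflects the geometry of $G$, the existence of a largest element. It holds for hyperbolic groups, and they showed that it fails for most mapping class groups, right-angled Artin groups and many $3$--manifold groups; see also \cite{anr}.

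This raises the question of how much of $G$ the order remembers. There is reason to expect little. The posets of any two finitely generated acylindrically hyperbolic groups embed in each other \cite[Section~2.2]{abo}, and we know of no earlier result which distinguishes even the posets of two non-abelian free groups. Our main result is that, for torsion-free hyperbolic groups, the order remembers everything.

\begin{thm}\label{thm:main}
Let $G$ and $G'$ be torsion-free hyperbolic groups. The posets $\H(G)$ and $\H(G')$ are isomorphic if and only if the groups $G$ and $G'$ are isomorphic.
\end{thm}

The isomorphism of posets is not assumed to respect types of actions, a topology, or any other structure. The theorem separates free groups of different ranks and surface groups of different genera. By Mostow rigidity, it also shows that $\H(\pi_1M)$ determines a closed hyperbolic manifold $M$ of dimension at least three up to isometry. Some hypothesis on torsion is needed, since $\H(G)$ does not detect finite normal subgroups. We do not address whether every isomorphism of posets is induced by an isomorphism of groups.

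The proof depends on a general supply of quasi-parabolic structures.

\begin{thm}\label{thm:qp}
Let $G$ be any group. Every general type structure on $G$ which dominates an orientable lineal structure is the least upper bound of two quasi-parabolic structures. In particular, every acylindrically hyperbolic group has at least $2^{\aleph_0}$ quasi-parabolic structures.
\end{thm}

Thus quasi-parabolic structures on mapping class groups, which appear as a possible case in \cite[Section~4.2]{ar}, do exist. They cannot come from the confining subsets of \cite{ccmt} when the group has no homomorphism onto $\Z$.

\subsection{About the proofs}

Suppose that $G$ acts on a non-proper hyperbolic graph, and that $\xi_1,\xi_2,\xi_3$ are rays with no long overlaps with translates of one another. Folding $\xi_i$ onto $g\xi_j$ equivariantly, in the spirit of Stallings \cite{stallings}, gives a new hyperbolic structure $z_{ij}^g$. Every structure below both $z_{12}^g$ and $z_{23}^{g'}$ is below $z_{13}^{gg'}$. So $\H(G)$ contains the multiplication table of $G$, in the same way as the lattices of Dowling \cite{dowling} do.

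The difficulty is to prove that a configuration with the same order-theoretic properties must come from rays. Here a quasimorphism serves as a height function. Comparison with quasi-parabolic structures detects the maps between actions which only fold the two sides of valleys. The relations in the configuration then colour these valleys, and an extremal argument finds a point from which segments of different colours issue. Ramsey's theorem promotes the segments to rays. This last step needs a lower bound on translation lengths, which we obtain from the gap theorem of Calegari--Fujiwara \cite{cf}.

Our quasi-parabolic structures are defined by weighted lengths of geodesics, as in the conformal deformations of Bonk--Heinonen--Koskela \cite{bhk}. They are related to Manning's construction of quasi-trees from quasimorphisms \cite{manning}.

\subsection{Organization}

Section \ref{sec:background} contains background. In Section \ref{sec:qp} we prove Theorem \ref{thm:qp} and characterize quasi-parabolic structures by the order. Section \ref{sec:foldings} studies foldings. In Section \ref{sec:frames} we reduce Theorem \ref{thm:main} to three propositions, which are proved in Sections \ref{sec:construct} and \ref{sec:rigid}.

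\section{Background}\label{sec:background}

\subsection{Hyperbolic structures}

A hyperbolic structure $x$ is represented by a symmetric generating set $T_x$ whose Cayley graph is hyperbolic. We write $d_x$ for the word metric, $|g|_x=d_x(1,g)$, and $\tau_x(g)=\lim|g^n|_x/n$. An \emph{$x$--geodesic} is the vertex sequence of a geodesic in the Cayley graph. We have $y\preceq x$ if and only if $T_x$ is bounded for $d_y$. We say that $x$ \emph{covers} $y$ if $y\prec x$ and no structure lies strictly between them. An \emph{atom} is a structure covering the trivial one.

Every non-trivial structure has a loxodromic element and is lineal, quasi-parabolic or of general type. Lineal structures are atoms \cite[Section~4]{abo}. We use two standard tools.

\begin{lem}[{\cite[Proposition~3.1]{bowditch}}]\label{lem:guess}
Suppose that each pair of vertices $u,v$ of a connected graph lies in a chosen connected subgraph $L(u,v)$. Suppose that, for some $C$, each $L(u,v)$ lies in the $C$--neighborhood of $L(u,t)\cup L(t,v)$ for all $t$, and has diameter at most $C$ when $d(u,v)\le1$. Then the graph is hyperbolic.
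\end{lem}

\begin{lem}[{see \cite[III.H.3.21]{bh}}]\label{lem:frink}
Let $M$ be a symmetric real function with $M(u,v)\le\max\{M(u,t),M(t,v)\}+C$ for all $u,v,t$. For all sufficiently small $\eps>0$ and all sequences $p_0,\dots,p_n$ with $n\geq 1$,
\[e^{\eps M(p_0,p_n)}\le 4\sum_{i=1}^n e^{\eps M(p_{i-1},p_i)}.\]
\end{lem}

\subsection{Quasimorphisms}

All quasimorphisms are homogeneous. A non-zero quasimorphism $q$ defines an orientable lineal structure $\ell_q$, whose bounded sets are those on which $q$ is bounded. Every orientable lineal structure has this form \cite[Section~4]{abo}. We have $\ell_q\preceq x$ if and only if $q$ is Lipschitz for $d_x$. If $\ell_{q'}\preceq\ell_q$, for instance if $|q'|\le C|q|$, then $q'$ is a multiple of $q$.

Suppose that $G$ fixes a point $\zeta$ in the boundary of the Cayley graph of $y$. The \emph{Busemann quasimorphism} is at bounded distance from the negative of a Busemann function at $\zeta$, and its absolute value is $\tau_y$; see \cite[Section~3]{ccmt}. With this sign convention it is positive on loxodromic elements attracted to $\zeta$. Let $\PP_q$ be the set of structures having a fixed point whose Busemann quasimorphism is a positive multiple of $q$. It consists of $\ell_q$ and of quasi-parabolic structures dominating $\ell_q$. Every quasi-parabolic structure lies in some $\PP_q$, and $q$ is unique up to a positive factor.

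\subsection{Trees from ultrapowers}\label{sec:ultra}

We use ultrapowers to avoid keeping track of constants. Fix a non-principal ultrafilter on $\N$, and write $A^*$ for the ultrapower of a set $A$. Elements of $A\subset A^*$ are \emph{standard}, and objects represented by sequences of standard objects are \emph{internal}. An element of $\R^*$ is \emph{finite} if its absolute value is bounded by a standard number. We use the \emph{overspill} principle: an internal property of all standard positive integers holds for all sufficiently small infinite integers, and an internal set of finite numbers has a standard bound.

For a generating set with word metric $d_z$ and $u,v\in G^*$, write $u\sim_z v$ if $d_z(u,v)$ is finite. Then $z\preceq x$ if and only if $u\sim_xv$ implies $u\sim_zv$. Let $\Lambda$ be the densely ordered group $\R^*/\{\text{finite numbers}\}$. If $x$ is hyperbolic, then $\T_x=G^*/{\sim_x}$ is a $\Lambda$--tree, whose segments are the images of internal $x$--geodesics. In particular, $[a,b]\subset[a,c]\cup[c,b]$. Moreover, a concatenation of non-degenerate segments is a segment if consecutive ones meet only at their common endpoint.

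If $\ell_q\preceq x$, then $q$ induces a \emph{height} $h\colon\T_x\to\Lambda$, which each element of $G^*$ changes by an additive constant. A non-degenerate segment is \emph{monotone} (or \emph{increasing}) if $h$ is strictly monotone (or strictly increasing) on it. A segment $[a,b]$ is a \emph{valley} if $h\le h(a)=h(b)$ on it. Its points of height less than $h(a)$ are \emph{below the top}. A \emph{germ} at $p$ is an equivalence class of increasing segments starting at $p$, two of them being equivalent if they share a non-degenerate initial segment.

An \emph{ascending path} is a map $\alpha$ from an initial interval of $\{0,1,\dots\}$ to $G$ for which $d_x(\alpha(a),\alpha(a+1))$ and $|q(\alpha(a))-q(\alpha(0))-a|$ are bounded by a given constant. It is a \emph{ray} if the interval is infinite. Ascending paths are uniform quasigeodesics for every $z$ with $\ell_q\preceq z\preceq x$. By overspill, the increasing segments are the images of the internal ascending paths with standard constant and infinite length in $\N^*$. Hence an increasing segment maps bijectively onto a segment of $\T_z$ when $z$ is hyperbolic.

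\section{Quasi-parabolic structures}\label{sec:qp}

Fix a non-zero quasimorphism $q$. A \emph{gauge} is a symmetric function $M\colon G\times G\to\R$ such that, for some $C$ and all $g,u,v$,
\begin{gather*}
|M(u,u)-q(u)|\le C,\qquad |M(gu,gv)-M(u,v)-q(g)|\le C,\\
M(u,v)\le\max\{M(u,g),M(g,v)\}+C.
\end{gather*}

\begin{lem}\label{lem:gauge}
Each gauge $M$ defines a structure in $\PP_q$ whose bounded sets are those on which $q(t)$ and $M(1,t)$ are bounded. Every element of $\PP_q$ arises in this way.
\end{lem}

\begin{proof}
The axioms give $M(u,v)\ge\max\{q(u),q(v)\}-2C$. Hence, up to additive errors, $\rho(u,v)=2M(u,v)-q(u)-q(v)$ is a left-invariant metric with the stated bounded sets. Choose $f$ with $q(f)>C$. Induction on $j\geq0$ shows that $M(1,f^j)-jq(f)$ is bounded. It follows that $uf^j$ and $vf^{j'}$ are uniformly $\rho$--close when their $q$--values are close and not much less than $M(u,v)$.

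Join $u$ to $v$ by following $u,uf,uf^2,\dots$ until $q$ exceeds $M(u,v)$, and then following the corresponding sequence for $v$ backwards. The steps have bounded $\rho$--length, and their number is at most linear in $\rho(u,v)$. So a large $\rho$--ball generates $G$, with word metric quasi-isometric to $\rho$. By the last axiom, these paths satisfy Lemma \ref{lem:guess}. The group fixes $\lim f^j$, and $q$ is Lipschitz, so the structure lies in $\PP_q$.

Conversely, let $y\in\PP_q$ have Busemann quasimorphism $q/\lambda$. Then $M(u,v)=\frac12(\lambda d_y(u,v)+q(u)+q(v))$ is, up to bounded error, $-\lambda$ times the Gromov product based at the fixed point. It is therefore a gauge, and it defines $y$.
\end{proof}

The maximum of two gauges is a gauge. So any $y_1,y_2\in\PP_q$ have a least upper bound $y_1\vee y_2$ in $\H(G)$. It lies in $\PP_q$, and its bounded sets are those bounded for both $y_1$ and $y_2$.

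Suppose that $\ell_q\preceq x$ and $\eps>0$. Summing over an $x$--geodesic $\gamma$ from $u$ to $v$, put
\[M_{x,q,\eps}(u,v)=\frac1\eps\log\sum_{p\in\gamma}e^{\eps q(p)}.\]
Since triangles are thin, this is a gauge, and the choice of $\gamma$ changes it by a bounded amount. Let $y_{x,q,\eps}\in\PP_q$ be the structure it defines. Clearly $y_{x,q,\eps}\preceq x$.

\begin{lem}\label{lem:cofinal}
\begin{enumerate}[(a)]
\item If $y\in\PP_q$ and $y\preceq x$, then $y\preceq y_{x,q,\eps}$ for some $\eps$.
\item A set is bounded for $x$ if it is bounded for both $y_{x,q,1}$ and $y_{x,-q,1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $M$ be a gauge for $y$. Then $M(p,p')-q(p)$ is bounded when $d_x(p,p')=1$. By Lemma \ref{lem:frink}, $M-M_{x,q,\eps}$ is bounded above for small $\eps$.

(b) The length of $\gamma$ is at most $\sum_{p\in\gamma}(e^{q(p)}+e^{-q(p)})$.
\end{proof}

We recall a theorem of Bestvina--Fujiwara \cite[Theorem~1]{bf}. Two loxodromic elements are \emph{equivalent} if arbitrarily long segments of an axis of one can be translated into a fixed neighborhood of an axis of the other, preserving orientation. If a general type structure $x$ has two inequivalent loxodromic elements, then their counting quasimorphisms span an infinite-dimensional space. By construction these quasimorphisms are Lipschitz for $d_x$.

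\begin{proof}[Proof of Theorem \ref{thm:qp}]
Let $\ell_q\preceq x$. By Lemma \ref{lem:cofinal}, $x$ is the least upper bound of the two structures $y_{x,\pm q,1}$. Choose $f$ with $q(f)>0$, and choose $g$ moving the repelling point of $f$ for $x$. The $x$--geodesic from $1$ to $f^ngf^{-n}$ passes uniformly close to $f^n$. Thus these elements are unbounded for $y_{x,q,1}$, while $q$ is constant on them. So $y_{x,q,1}$ is not lineal, and the same holds for $-q$.

An acylindrically hyperbolic group has an acylindrical structure of general type \cite{osin}, and this has inequivalent loxodromic elements \cite{bf}. It therefore dominates at least $2^{\aleph_0}$ structures $\ell_q$.
\end{proof}

The second half of the next proof is closely related to the description of minimal general type actions by Osin--Oyakawa \cite{oo}.

\begin{lem}\label{lem:atoms}
Every non-trivial structure below an element of $\PP_q$ lies in $\PP_q$. A structure is quasi-parabolic if and only if it is not an atom and dominates exactly one atom.
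\end{lem}

\begin{proof}
Let $z\preceq y\in\PP_q$ be non-trivial. Choose $f$ loxodromic for $z$, and hence for $y$, with $q(f)>0$. For each $g$, the distances $d_y(gf^n,f^n)$, $n\ge0$, are bounded, so the same holds for $d_z$. Thus $G$ fixes the attracting point of $f$ for $z$. Since $\tau_z\le C\tau_y$, the Busemann quasimorphism is a positive multiple of $q$. In particular, $\ell_q$ is the only atom below $y$.

It remains to show that a general type structure $x$ which is not an atom dominates two atoms. Let $z\prec x$ be non-trivial. The ratio $\tau_z/\tau_x$ takes the same value on equivalent loxodromic elements for $x$. If all of these were equivalent, we would have $\tau_z=c\tau_x$ on $G$, with $c>0$. As $x$ is of general type, there are a finite set $E$ and a constant $C$ with $|g|_x\le\max_{t\in E}\tau_x(gt)+C$ for all $g$. This would give $x\preceq z$. Hence the Bestvina--Fujiwara theorem applies to $x$.
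\end{proof}

\begin{cor}\label{cor:Pq}
Let $\Phi\colon\H(G)\to\H(G')$ be an isomorphism, with $G$ and $G'$ non-elementary hyperbolic. For each non-zero quasimorphism $q$ on $G$ there is $q'$ on $G'$ with $\Phi(\ell_q)=\ell_{q'}$, $\Phi(\PP_q)=\PP_{q'}$ and $\Phi(\PP_{-q})=\PP_{-q'}$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:atoms}, $\Phi$ matches the quasi-parabolic structures. The sets $\PP_q\setminus\{\ell_q\}$ are non-empty, by the proof of Theorem \ref{thm:qp} for the largest structure. They are closed under $\vee$, so by Lemma \ref{lem:atoms} they are the components of the comparability graph on quasi-parabolic structures. Exactly two components lie above $\ell_q$.
\end{proof}

\section{Foldings}\label{sec:foldings}

Fix $x\in\H(G)$ and $q$ with $\ell_q\preceq x$, and write $\T=\T_x$.

\begin{defn}
A structure $z\preceq x$ is a \emph{$q$--folding} of $x$ if it dominates every $y\in\PP_q$ with $y\preceq x$.
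\end{defn}

By Lemma \ref{lem:cofinal}, this says that $q(t)$ and each $M_{x,q,\eps}(1,t)$ are bounded for $t\in T_z$. Any structure between a $q$--folding and $x$ is a $q$--folding.

A segment $[a,b]\subset\T$ is \emph{$z$--closed} if $a\sim_zb$. A point of a segment $\gamma$ is \emph{$z$--visible} in $\gamma$ if it is not below the top of a $z$--closed valley in $\gamma$. Two germs are \emph{$z$--equivalent} if they have representatives with the same range of heights whose points of equal height are related by $\sim_z$. For hyperbolic $z$ it is enough to check this at the two ends.

\subsection{The geometry of a folding}

\begin{lem}\label{lem:valley}
Let $z$ be a $q$--folding of $x$.
\begin{enumerate}[(a)]
\item There is $R$ such that each $z$--geodesic lies within $d_z$--distance $R$ of any $x$--geodesic with the same endpoints. So the image of $[a,b]\subset\T$ in $\T_z$ contains the segment $[a,b]_z$ of $\T_z$.
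\item Every $z$--closed segment is a valley, and every valley in it is $z$--closed.
\item Every $z$--visible point of $[a,b]$ maps into $[a,b]_z$.
\item There is a standard $D$ with the following property. Any two internal $x$--geodesics representing $z$--equivalent germs have vertices, infinitely far from their initial points, at $d_z$--distance at most $D$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $T_x\subset T_z$. Let $C_0$ be a Lipschitz constant of $q$ for $d_z$. If $d_z(u,v)\le r$, then Lemma \ref{lem:frink} gives
\[M_{x,q,\eps}(u,v)\le q(u)+C_0r+C_\eps\log(r+2).\]
Apply this to the first and last vertices of an $x$--geodesic in a $d_z$--ball. Since $\eps$ is arbitrary, we get a function $V$ with $\log V(r)=o(r)$ such that
\begin{equation}\label{eq:growth}
\text{an $x$--geodesic has at most $V(r)$ vertices in a $d_z$--ball of radius $r$.}
\end{equation}

(a) Let $o$ lie on a $z$--geodesic joining the endpoints of an $x$--geodesic $\gamma$. Apply Lemma \ref{lem:frink} to minus the Gromov product for $d_z$ based at $o$. We get $\sum_{p\in\gamma}e^{-\kappa d_z(o,p)}\ge c$, with uniform $\kappa,c>0$. If $\gamma$ avoids the $R$--ball about $o$, the sum is at most $\sum_{r>R}V(r)e^{-\kappa r}$. This is less than $c$ for large $R$.

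(b) Let $\gamma$ be an internal $x$--geodesic from $a$ to $b\sim_za$. Then $h(a)=h(b)$ and $\sum_{p\in\gamma}e^{q(p)-q(a)}$ is finite, so $[a,b]$ is a valley. We first show that
\begin{equation}\label{eq:top}
p\in[a,b]\ \text{ and }\ h(p)=h(a)\quad\Longrightarrow\quad p\sim_za.
\end{equation}
If not, let $o_n$ be the point at standard distance $n$ from $a$ on a $z$--geodesic to $p$. For large $n$ it is also uniformly close to a $z$--geodesic from $b$ to $p$. By (a), it is uniformly close to vertices $u_n$ and $v_n$ of $\gamma$ on opposite sides of $p$. As $d_z(u_n,v_n)$ is uniformly bounded, $q(u_n)\ge q(p)-C$ with $C$ independent of $n$. There are infinitely many distinct $u_n$, which contradicts the finiteness of the sum.

Now let $[p,p']\subset[a,b]$ be a valley, with $p$ nearer to $a$, and suppose $p\not\sim_zp'$. An interior point $o$ of $[p,p']_z$ lies in $[a,p]_z$ or $[p',b]_z$; say the former. By (a), $o$ is the image of some $u\in[a,p]$ and some $v\in[p,p']$. Then $[u,v]$ is $z$--closed and $h(p)\ge h(v)$. By \eqref{eq:top}, $p$ maps to $o$, a contradiction.

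(c) Suppose that $p\in[a,b]$ maps outside $[a,b]_z$. Its projection to $[a,b]_z$ is the image of some $u\in[a,p]$ and $v\in[p,b]$. By \eqref{eq:top}, $p$ is below the top of $[u,v]$.

(d) Take $z$--geodesics joining the ends of suitable representatives. Their middle parts are uniformly close. Now apply (a).
\end{proof}

Let $\dd\ne\ee$ be $z$--equivalent germs. The \emph{arc} from $\dd$ to $\ee$ is the segment joining the upper ends, or \emph{tips}, of short representatives of equal height. It is $z$--closed, and by (b) it begins by descending along $\dd$ and ends by ascending along $\ee$.

Two $q$--foldings are \emph{disjoint} if no non-degenerate segment is closed for both. This can be expressed in terms of the order.

\begin{lem}\label{lem:disjoint}
Two $q$--foldings $z_1,z_2$ are disjoint if and only if every $y\in\PP_{-q}$ with $y\preceq x$ satisfies $y\preceq y_1\vee y_2$ for some $y_i\in\PP_{-q}$ with $y_i\preceq z_i$.
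\end{lem}

\begin{proof}
Suppose the condition holds. A set bounded for $z_1$ and $z_2$ is then bounded for $y_{x,-q,1}$. It is also bounded for $y_{x,q,1}$, and hence for $x$. So $z_1,z_2$ are disjoint.

Conversely, suppose they are disjoint. A point of a segment cannot be below the top of both a $z_1$--closed and a $z_2$--closed subsegment. Indeed, these would share a non-degenerate valley, which would be closed for both by Lemma \ref{lem:valley}(b). By Lemma \ref{lem:valley}(c), each vertex of an $x$--geodesic is therefore uniformly $d_{z_i}$--close to the corresponding $z_i$--geodesic, for some $i$. By \eqref{eq:growth}, $M_{x,-q,\eps}-\max_iM_{z_i,-q,\eps}$ is bounded above for each $\eps$. Lemma \ref{lem:cofinal}(a) finishes the proof.
\end{proof}

\subsection{Folding bouquets}

Let $I$ be a finite set of labels. A \emph{bouquet} is a tuple $(\alpha_i)_{i\in I}$ of ascending paths with the same domain. Let $\mathcal B$ be a family of bouquets with a common constant, whose initial points lie in a $d_x$--bounded set. Define $\zip(\mathcal B)$ to be the class of the generating set obtained by adding to $T_x$ all the elements $\alpha_i(a)^{-1}\alpha_j(a)$, for $(\alpha_i)\in\mathcal B$.

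A \emph{copy} is a pair consisting of $g\in G^*$ and a bouquet $(\alpha_i)\in\mathcal B^*$ of infinite length. Its \emph{arms} are the images of the $g\alpha_i$ in $\T$. They issue from a common \emph{root}, where they define the \emph{root germs}. A \emph{chain} of length $m$ consists of germs $\dd_0,\dots,\dd_m$ and copies $B_1,\dots,B_m$, with $B_t\ne B_{t+1}$, such that $\dd_{t-1}$ and $\dd_t$ lie at equal heights on different arms of $B_t$. We call $\mathcal B$ \emph{admissible} if:
\begin{enumerate}[(B1)]
\item arms with different labels, of any copies, share no germ;
\item distinct copies have no common root germ;
\item the lengths of chains have a standard bound.
\end{enumerate}

Assume (B1) and (B2), and let $o_t$ be the root of $B_t$ in a chain. Then $o_t\ne o_{t+1}$, since otherwise the two arms containing $\dd_t$ would have the same root germ. The segment $[o_t,o_{t+1}]$ lies in the union of these two arms, which have the same label. By (B1),
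\begin{equation}\label{eq:chain}
\begin{minipage}{0.85\textwidth}
the segment between the tips of $\dd_0$ and $\dd_m$ passes through $o_1,\dots,o_m$ in order, and changes label exactly at these points.
\end{minipage}
\end{equation}

\begin{lem}\label{lem:zip}
If $\mathcal B$ is admissible, then $w=\zip(\mathcal B)$ is hyperbolic and is a $q$--folding of $x$. Two distinct germs at the same point are $w$--equivalent if and only if they are root germs of one copy.
\end{lem}

\begin{proof}
\emph{Closed segments.} Call a pair of points of equal height on one copy a \emph{rung}. The endpoints of a $w$--closed segment $\gamma$ are joined by a finite sequence of rungs. Let $V_1,\dots,V_n$ be the segments spanned by these rungs. Each is a valley made of two monotone segments. Their union $Y$ is a finite tree with monotone edges, and it contains $\gamma$. Thus $\gamma$ is a piecewise monotone valley.

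Let $\lambda$ be at most the height of the endpoints, and let $Y_0$ be a component of $Y\cap\{h\le\lambda\}$. Each $V_t$ meeting $Y_0$ enters and leaves it at the two points of a rung of height $\lambda$. The next $V_{t'}$ to meet $Y_0$ enters where $V_t$ left, since $Y$ is a tree. So all points of $Y_0$ of height $\lambda$ are joined by sequences of rungs. In particular, every valley in $\gamma$ is $w$--closed.

Let $p$ be below the top of $\gamma$, and take the maximal subsegment about $p$ on which $h\le h(p)$. The segment $\gamma$ leaves it along two germs. Apply the previous paragraph with $\lambda>h(p)$ so close to $h(p)$ that no vertex of $Y$ has height in $(h(p),\lambda]$. This joins the two germs by a sequence of germs, consecutive ones lying on a common copy. A shortest such sequence is a chain. Together with \eqref{eq:chain}, this proves the last assertion of the lemma.

By (B3), the chain has bounded length. Uniform quasigeodesics which share a germ are uniformly close in the middle of their overlap. Hence there is a standard $D$ such that a point which is not $w$--visible in an internal $x$--geodesic is below the top of a subpath whose endpoints are at $d_w$--distance at most $D$.

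\emph{Hyperbolicity.} Let $p$ be a vertex of an $x$--geodesic $\gamma$ from $u$ to $v$. Among the subpaths containing $p$ whose endpoints are at $d_w$--distance at most $D$, choose $\gamma_p$ so that $q$ is maximal at its initial vertex $\pi(p)$. Let $L(u,v)$ join $u$, the successive points $\pi(p)$, and $v$ by $w$--geodesics.

Consider this construction for internal $\gamma$. The point $\pi(p)$ is visible, since otherwise a competing subpath with higher endpoints would contain $\gamma_p$. If $p$ is visible, then $h(p)=h(\pi(p))$, and so $p\sim_w\pi(p)$. If adjacent vertices $p,p'$ are not visible, then $\gamma_p$ and $\gamma_{p'}$ each contain both. So they are overlapping valleys with the same top, and $\pi(p)\sim_w\pi(p')$. Thus, modulo $\sim_w$, the path $L(u,v)$ consists exactly of the visible points of $[u,v]$.

A sequence of counterexamples to a hypothesis of Lemma \ref{lem:guess} would give an internal counterexample modulo $\sim_w$. If $u\sim_wv$, then all visible points of $[u,v]$ are related to $u$. So it suffices to show that a visible point $p$ of $[u,v]$ is related to a visible point of $[u,t]$ or $[v,t]$.

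Let $o$ be the center of the tripod on $u,v,t$. We may assume that $p\in[u,o]$ and that $p$ is below the top of a closed segment $\gamma_1\subset[u,t]$. Since $p$ is visible in $[u,v]$, we have $h\le h(p)$ on $[p,o]$, and $\gamma_1$ extends past $o$. Let $p'$ be the first point of $[o,t]$ of height $h(p)$. Then $p'\sim_wp$. Suppose $p'$ is below the top of a closed segment $\gamma_2\subset[v,t]$. Then $\gamma_2$ extends past $o$ towards $v$. Let $\lambda>h(p)$ be the lower of the tops of $\gamma_1,\gamma_2$. The first points of height $\lambda$ on $[o,u]$ and on $[o,v]$ are both related to the first such point on $[o,t]$. They therefore bound a closed subsegment of $[u,v]$ with $p$ below its top, a contradiction. So $p'$ is visible in $[v,t]$, and $w$ is hyperbolic.

Finally, an $x$--geodesic from $\alpha_i(a)$ to $\alpha_j(a)$ is uniformly close to the two paths. So $\sum e^{\eps(q(p)-a)}$, taken over this geodesic, is bounded by a geometric series. Hence $w$ is a $q$--folding.
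\end{proof}

From now on we identify rays at bounded distance, or equivalently, rays with the same root germ.

\begin{lem}\label{lem:standard}
Let $\alpha,\alpha'$ be rays, and suppose that the root germ of $\alpha$ has trivial stabilizer in $G^*$. If $g\in G^*$ takes this germ to the root germ of $\alpha'$, then $g\in G$. Consequently, an admissible pair of rays $\{\alpha,\beta\}$ is determined by $\zip(\alpha,\beta)$ up to translation by $G$.
\end{lem}

\begin{proof}
For a standard $C$, let $E_L=\{u\in G^*: d_x(u\alpha(a),\alpha'(a))\le C\text{ for }a\le L\}$. We may choose $C$ so that $g\in E_L$ for all standard $L$. For infinite $L$ this set has at most one element, so the same holds for some standard $L$. That $E_L$ is the ultrapower of a singleton in $G$. The consequence follows from Lemma \ref{lem:zip}.
\end{proof}

\section{Frames and the main theorem}\label{sec:frames}

\begin{defn}
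Let $\ell_q\preceq x$, and let $I$ be a finite set with $|I|\ge5$. A \emph{frame} over $(x,q)$ is a family of structures $z_{ij}=z_{ji}$, for distinct $i,j\in I$, satisfying the following.
\begin{enumerate}[(F1)]
\item $x$ covers each $z_{ij}$.
\item For $J\subset I$ with $|J|\ge2$, the $z_{ij}$ with $i,j\in J$ have a greatest lower bound $z_J$, and it is a $q$--folding of $x$.
\item For distinct $i,j,l$, the foldings $z_{il}$ and $z_{jl}$ are disjoint, and $z_{ij}$ dominates all their common lower bounds.
\item For distinct $i,j,i',j'$, there is a quasimorphism $\tilde q$ such that $z_{ij}$ is a $\tilde q$--folding of $x$ and $z_{i'j'}$ is a $(-\tilde q)$--folding of $x$.
\end{enumerate}
An admissible bouquet of rays $(\xi_i)$ is \emph{separated} if the structures $\zip(\xi_i,\xi_j)$ satisfy (F4).
\end{defn}

Theorem \ref{thm:main} rests on the following three propositions.

\begin{prop}\label{prop:exist}
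Let $G$ be a non-elementary torsion-free hyperbolic group, and let $I$ be finite. There are a structure $x$ dominating all orientable lineal structures, a quasimorphism $q$, and a separated bouquet $(\xi_i)_{i\in I}$ for $(x,q)$.
\end{prop}

\begin{prop}\label{prop:twist}
Let $(\xi_i)_{i\in I}$ be a separated bouquet, with $|I|\ge5$, and let $g_i\in G$. Then $(g_i\xi_i)$ is separated, and the structures $\zip(g_i\xi_i,g_j\xi_j)$ form a frame.
\end{prop}

\begin{prop}\label{prop:rigid}
Suppose that $\inf_{g\ne1}\tau_x(g)>0$, and let $(z_{ij})$ be a frame over $(x,q)$ indexed by $I$. There are $J\subset I$ with $|I\setminus J|\le2$ and a separated bouquet $(\xi_i)_{i\in J}$ such that $z_{ij}=\zip(\xi_i,\xi_j)$ for $i,j\in J$.
\end{prop}

The hypothesis on translation lengths is supplied by the next lemma.

\begin{lem}\label{lem:gap}
If $G$ is torsion-free hyperbolic and $x$ dominates all orientable lineal structures, then $\inf_{g\ne1}\tau_x(g)>0$.
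\end{lem}

\begin{proof}
If $g$ is non-zero in $H_1(G;\R)$, then some element of a fixed finite basis of $\operatorname{Hom}(G,\Z)$ has absolute value at least $1$ on $g$. These homomorphisms are Lipschitz for $d_x$, which gives a lower bound for $\tau_x(g)$.

Let $Q_0$ be the space of quasimorphisms vanishing on a finite subset of $G$ which maps to a basis of $H_1(G;\R)$. The defect $\Delta$ is a complete norm on $Q_0$, and evaluations are continuous \cite[Chapter~2]{calegari}. By the uniform boundedness principle, $|q|\le C\Delta(q)$ on $T_x$ for all $q\in Q_0$. Hence $|q(g)|\le(C+1)\Delta(q)\tau_x(g)$. For $g$ trivial in $H_1(G;\R)$, Bavard duality gives $2\operatorname{scl}(g)\le(C+1)\tau_x(g)$. By \cite{cf}, $\operatorname{scl}$ has a positive lower bound on those elements of a hyperbolic group which have no positive power conjugate to its inverse. As $G$ is torsion-free, this includes every $g\ne1$.
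\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} using Propositions \ref{prop:exist}--\ref{prop:rigid}]
The trivial group and $\Z$ have one and two structures, respectively, and non-elementary hyperbolic groups have infinitely many. So let $\Phi\colon\H(G)\to\H(G')$ be an isomorphism, with both groups non-elementary.

Take $x$, $q$ and $(\xi_i)$ from Proposition \ref{prop:exist}, with $17$ labels. Let $x'=\Phi(x)$, and take $q'$ from Corollary \ref{cor:Pq}. By that corollary and Lemma \ref{lem:disjoint}, $\Phi$ matches frames over $(x,q)$ with frames over $(x',q')$. Also $x'$ dominates all orientable lineal structures, so Proposition \ref{prop:rigid} applies to both $x$ and $x'$. After discarding two labels, we obtain a separated bouquet $(\xi'_i)$ in $G'$ with
\[\Phi(\zip(\xi_i,\xi_j))=\zip(\xi_i',\xi_j').\]
Divide the remaining labels into sets $I_1,I_2,I_3$ of five elements each.

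Given $g_1,g_2,g_3\in G$, translate $\xi_i$ by $g_a$ for $i\in I_a$, and apply $\Phi$ to the resulting frame. Apart from at most two labels, the image comes from a separated bouquet $(\eta_i)$. If $i,j\in I_a$ are surviving labels, then $\{\eta_i,\eta_j\}$ is a translate of $\{\xi'_i,\xi'_j\}$ by Lemma \ref{lem:standard}. At least three labels of $I_a$ survive. By (B1) and (B2), there is therefore a single $k_a\in G'$ with $\eta_i=k_a\xi'_i$ for all of them.

It follows that for $a<b$ and $g\in G$ there is $\theta_{ab}(g)\in G'$ such that
\begin{equation}\label{eq:theta}
\Phi(\zip(\xi_i,g\xi_j))=\zip(\xi'_i,\theta_{ab}(g)\xi'_j)
\end{equation}
for all $i\in I_a$ and $j\in I_b$ outside a set of at most two labels. Some pair $(i,j)$ avoids any two such sets, so $\theta_{ab}(g)$ is unique by Lemma \ref{lem:standard}. By construction, $\theta_{ab}(g_a^{-1}g_b)=k_a^{-1}k_b$. Hence $\theta_{ab}(1)=1$ and
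\[\theta_{12}(g)\,\theta_{23}(g')=\theta_{13}(gg').\]
So the three maps are equal to one homomorphism $\theta\colon G\to G'$. The same argument for $\Phi^{-1}$ and the same two bouquets gives $\theta'\colon G'\to G$. Applying \eqref{eq:theta} and its analogue for $\Phi^{-1}$ at a pair $(i,j)$ where both hold shows that $\theta$ and $\theta'$ are mutually inverse.
\end{proof}

\section{Constructing frames}\label{sec:construct}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
The group $G$ contains a malnormal quasiconvex free subgroup of rank two \cite{kapovich}, and hence one of any finite rank. Choose such a subgroup $E$ with basis $a_0,b_0$ and $f_i$, $i\in I$, and put $F=\langle a_0,b_0\rangle$. Then $G$ is hyperbolic relative to $E$, and also relative to $F$ \cite[Theorem~7.11]{bowditchrel}.

Choose long cyclically reduced words $W_1,W_2$ in the commutator subgroup of a free group of rank two which satisfy $C'(1/10)$. Define
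\[a_{m+1}=W_1(a_m,b_m),\qquad b_{m+1}=W_2(a_m,b_m).\]
These relations present $F$ on the set $T$ of all $a_m^{\pm1},b_m^{\pm1}$. They have bounded length and satisfy $C'(1/6)$. So the $a_m$ are distinct, and the Cayley graph of $F$ for $T$ is hyperbolic.

Let $S$ be a finite symmetric generating set of $G$ containing the $f_i$. A hyperbolic structure on a peripheral subgroup induces one on the whole group (\cite{aho}, \cite[Section~5]{abo}). That is, $x=[S\cup T]$ is hyperbolic. For $m\ge1$, the elements $a_m$ and $b_m$ are products of a bounded number of commutators. Thus every quasimorphism on $G$ is bounded on $S\cup T$.

By \cite{ho}, quasimorphisms on $E$ extend to $G$. Let $q_i$ extend the exponent sum of $f_i$, and put
\[q=\sum_iq_i,\qquad \xi_i(m)=f_ia_1f_ia_2\cdots f_ia_m.\]
Then $q(\xi_i(m))=m$, so the $\xi_i$ are rays. We claim that if $g\xi_i$ and $\xi_j$ share a germ, where $g\in G^*$, then $i=j$ and $g=1$.

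As $q$ vanishes on $F$, the words defining the rays label quasigeodesics in the relative Cayley graph for $S\sqcup F$. A shared germ gives an internal quadrilateral there, with infinitely long sides on $g\xi_i$ and $\xi_j$ and two geodesic sides of finite length. In a quadrilateral with uniformly quasigeodesic sides, an isolated $F$--component has bounded $S$--length \cite[Proposition~4.14]{dgo}. An edge of the side on $\xi_j$ which is labelled $a_m$ and is infinitely far from the short sides has infinite $S$--length. The $F$--edges of $\xi_j$ lie in distinct cosets of $F$, so such an edge lies in the same coset as an $F$--edge of $g\xi_i$. In particular $g\in E^*$.

Apply this to edges labelled $a_{m-1}$ and $a_{m+1}$. By normal forms in the free product $E=F*\langle f_i:i\in I\rangle$, the path labelled $f_ja_mf_j$ between these two cosets is also a subpath of $g\xi_i$. Each $a_m$ occurs once in each ray, so $i=j$ and $g=1$.

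The claim gives (B1)--(B3). For (F4), take $\tilde q=q_i+q_j-q_{i'}-q_{j'}$. Then $\xi_i,\xi_j$ are ascending for $\tilde q$, and $\xi_{i'},\xi_{j'}$ are ascending for $-\tilde q$. So the last paragraph of the proof of Lemma \ref{lem:zip} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:twist}]
Conditions (B1) and (B2) clearly pass to $(g_i\xi_i)$. Consider a chain for this bouquet, with copies given by $u_1,\dots,u_m\in G^*$, and let $c(t)$ be the label of $\dd_t$. Put $v_1=1$ and
\[v_{t+1}=v_t\,g_{c(t)}^{-1}u_t^{-1}u_{t+1}\,g_{c(t)}.\]
Translation by $v_tg_{c(t)}^{-1}u_t^{-1}$ takes the two arms containing $\dd_t$ to $v_t\xi_{c(t)}$ and $v_{t+1}\xi_{c(t)}$, and preserves heights above the roots. So the $v_t$ give a chain of length $m$ for $(\xi_i)$. This proves (B3).

The geodesic from $g_i\xi_i(a)$ to $g_j\xi_j(a)$ is at bounded Hausdorff distance from the union of the two initial segments. Translating a ray changes any quasimorphism along it by a bounded amount. So (F4) is preserved.

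We may now assume that all $g_i=1$. The structure $\zip((\xi_i)_{i\in J})$ is a $q$--folding by Lemma \ref{lem:zip}. It is generated by the generators of the $z_{ij}=\zip(\xi_i,\xi_j)$ with $i,j\in J$, so it is their greatest lower bound. This is (F2). Each generator of $z_{ij}$ is a product of a generator of $z_{il}$ and one of $z_{jl}$, which gives the second part of (F3).

A non-degenerate $z_{ij}$--closed segment is a piecewise monotone valley. At a lowest point it contains two $z_{ij}$--equivalent germs. By Lemma \ref{lem:zip}, they are the root germs of a translate of $(\xi_i,\xi_j)$. Their labels determine $\{i,j\}$, which proves disjointness.

Finally, suppose $z_{ij}\preceq w\prec x$. Then we may choose this segment to be $w$--closed. By Lemma \ref{lem:valley}(b), the root germs of $\xi_i$ and $\xi_j$ are $w$--equivalent. By overspill, $d_w(\xi_i(a),\xi_j(a))$ is bounded over standard $a$. Thus $w=z_{ij}$, which proves (F1).
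\end{proof}

\section{Rigidity of frames}\label{sec:rigid}

In this section we prove Proposition \ref{prop:rigid}. Fix a frame as in its statement. We begin with a consequence of the usual coning-off construction; compare \cite{kr}.

\begin{lem}\label{lem:cover}
Suppose that $z\in\H(G)$ dominates every common lower bound of $w,z_1,\dots,z_r\in\H(G)$. There is a standard $C$ with the following property. If $a\sim_zb$, then $[a,b]_w\subset\T_w$ is degenerate or is covered by at most $Cd_z(a,b)$ segments $[a',b']_w$, each with $d_{z_t}(a',b')\le1$ for some $t$.
\end{lem}

\begin{proof}
Add to $T_w$ all $u^{-1}v$, where $u,v$ lie on a $w$--geodesic from $1$ to an element of some $T_{z_t}$. The resulting Cayley graph is hyperbolic, by Lemma \ref{lem:guess} applied to $w$--geodesics. It defines a common lower bound, so $a$ and $b$ are joined in it by at most $Cd_z(a,b)$ edges. In $\T_w$, each edge is degenerate or spans a subsegment of some $[a',b']_w$.
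\end{proof}

\subsection{Colours}

An \emph{$ij$--segment} is a non-degenerate subsegment of a $z_{ij}$--closed segment. A monotone segment has \emph{colour $i$} if it is an $il$--segment for every $l\ne i$. A germ has colour $i$ if some representative does. Colours are invariant under $G^*$.

\begin{lem}\label{lem:colour}
No segment has two colours. Every $z_J$--closed segment is a finite union of segments with colours in $J$. There is a standard $k$ such that the arc between any two distinct $z_I$--equivalent germs changes colour at most $k$ times. The same holds for any segment whose endpoints are at $d_{z_I}$--distance at most the constant $D$ of Lemma \ref{lem:valley}(d) for $z_I$.
\end{lem}

\begin{proof}
First, no increasing segment $[p,p']$ is both an $ij$--segment and an $i'j'$--segment with $i,j,i',j'$ distinct. Indeed, an $ij$--segment $[p,p']$ extends beyond $p$ to a $z_{ij}$--closed valley with endpoint $p'$. Let $\tilde h$ be the height defined by $\tilde q$ from (F4). Since $p\not\sim_{z_{ij}}p'$, Lemma \ref{lem:valley}(b) and \eqref{eq:top}, applied to $\tilde q$, give $\tilde h(p)<\tilde h(p')$. For an $i'j'$--segment we get the opposite inequality. In particular, colours are unique.

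Second, suppose that $\gamma$ is both an $ij$--segment and an $il$--segment, where $j\neq l$. By disjointness and Lemma \ref{lem:valley}(b), it contains no non-degenerate valley. It follows that
\begin{equation}\label{eq:peak}
\text{$h$ is strictly increasing from each end of $\gamma$ to a highest point.}
\end{equation}
To see this, suppose that $p$ precedes $r$ on the way to a highest vertex, and $h(r)\le h(p)$. If $[p,r]$ is not itself a valley, take a highest vertex $p_1$ of $[p,r]$. There is then a non-degenerate valley from $p_1$ to the first vertex, at or after $r$, where $q\ge q(p_1)$.

Now apply Lemma \ref{lem:cover} with $w=x$. By (F3) and \eqref{eq:peak}, a $z_{ij}$--closed segment splits into finitely many monotone pieces, each of which is, for every $l\ne i,j$, an $il$--segment or a $jl$--segment. By the first paragraph, the same alternative holds for all $l$. So each piece has colour $i$ or $j$. By (F2), a $z_J$--closed segment is covered by finitely many $z_{ij}$--closed segments with $i,j\in J$. At each stage the number of pieces is bounded in terms of the distance between the endpoints, so Lemma \ref{lem:valley}(d) gives $k$.
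\end{proof}

\begin{lem}\label{lem:partner}
Let $\dd$ be a germ of colour $i$, and let $l\ne i$. Then $\dd$ is $z_{il}$--equivalent to a germ of colour $l$. We call such a germ an \emph{$l$--partner} of $\dd$.
\end{lem}

\begin{proof}
Choose $j\ne i,l$ and a $z_{ij}$--closed segment $[a,b]$ containing $\dd$. By disjointness and Lemma \ref{lem:valley}(b), all its points are $z_{il}$--visible. So $\dd$ maps into $[a,b]_{z_{il}}$. By (F3) and Lemma \ref{lem:cover} with $w=z_{il}$, this segment is covered by finitely many $[a',b']_{z_{il}}$ with $a'\sim_{z_{jl}}b'$. By Lemmas \ref{lem:valley}(a) and \ref{lem:colour}, it is then covered by the images of finitely many segments of colour $j$ or $l$. These images are segments, so one of them contains the image of a representative of $\dd$. Thus $\dd$ is $z_{il}$--equivalent to a germ $\ee$ of colour $j$ or $l$. The arc from $\dd$ to $\ee$ is $z_{il}$--closed, so the colour is $l$.
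\end{proof}

\subsection{Finding a root}

\begin{lem}\label{lem:root}
There are a colour $c$ and a non-empty set $\mathcal R$ of $z_I$--equivalent germs at $1\in\T$, with colours in $I\setminus\{c\}$, such that each germ of $\mathcal R$ of colour $i$ has a $j$--partner in $\mathcal R$ for every $j\ne i,c$.
\end{lem}

\begin{proof}
Coloured germs exist because $z_{ij}\ne x$. In the $z_I$--class of one, choose two germs whose arc has the largest possible number of colour changes. This number is positive by Lemma \ref{lem:partner}. Let $\dd_0$ be the first germ, let $s$ be the last point where the arc changes colour, and let $c$ be the colour just before $s$. After translating, we may assume $s=1$.

Let $\mathcal E$ be the set of germs $\ee$ in the class such that the arc from $\dd_0$ to $\ee$ passes through $s$ and changes colour there. By maximality, such an arc has a single colour $i\ne c$ after $s$.

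Let $\ee'$ be a $j$--partner of $\ee\in\mathcal E$, where $j\ne i$. The arc from $\ee$ to $\ee'$ passes through $s$. Otherwise the arc from $\dd_0$ to $\ee'$ would leave $s$ in colour $i$ and end in colour $j$, contradicting maximality. So the segment from $s$ to the tip of $\ee$ is an $ij$--segment for all $j\ne i$. The tip is a highest point, so this segment is increasing by \eqref{eq:peak}. Let $\mathcal R$ be the set of germs at $s$ of these segments.

If $j\ne c$, then the arc from $\ee$ to $\ee'$ avoids the colour $c$, so it does not continue from $s$ towards $\dd_0$. Hence $\ee'\in\mathcal E$. The two corresponding increasing segments start at $s$ and have tips related by $\sim_{z_{ij}}$, so their germs are $z_{ij}$--equivalent. For the same reason, all germs in $\mathcal R$ are $z_I$--equivalent.
\end{proof}

Let $K=\{g\in G^*:|g|_x\text{ is finite}\}$ be the stabilizer of $1\in\T$. The next lemma is the only place where the hypothesis on $\tau_x$ is used.

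\begin{lem}\label{lem:free}
There is $J\subset I\setminus\{c\}$ with $|I\setminus J|\le2$ and the following property. If $\dd\in\mathcal R$ has colour in $J$, and $g\dd$ is $z_J$--equivalent to $\dd$ for some $g\in K$, then $g=1$.
\end{lem}

\begin{proof}
Suppose that $\dd\in\mathcal R$ has colour in a set $J'\subset I$ with $|J'|\ge 2$, and that $1\ne g\in K$ preserves its $z_{J'}$--class. Represent $\dd$ by an internal geodesic $\gamma$ from $1$ which has a single colour. By Lemma \ref{lem:valley}(d), for every standard $m$ there are vertices $v,v'\in\gamma$ with
\begin{equation}\label{eq:overspill}
|v|_x,|v'|_x\ge m,\qquad d_{z_{J'}}(g^mv,v')\le D.
\end{equation}
By overspill, this holds for all sufficiently small infinite $m$. The powers of $g$ form a quasigeodesic with standard constants, since $\tau_x(g)$ has a standard positive lower bound. So $[1,g^m]$ is non-degenerate.

If $q(g)$ were infinitesimal, $h$ would be constant on $[1,g^m]$ for small infinite $m$. Then $[v',1]\cup[1,g^m]\cup[g^m,g^mv]$ would be a closed segment which is not piecewise monotone, contrary to Lemma \ref{lem:colour}. So, after inverting $g$ if necessary, $[1,g^m]$ is increasing, and so is $[1,g^mv]$. Its germ $\ee_g$ is $z_{J'}$--equivalent to $\dd$, and hence has colour in $J'$.

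Now take $J'=I$, so that the class does not depend on $\dd\in\mathcal R$. Suppose that $g$ and $g'$ give germs $\ee_g,\ee_{g'}$ of different colours. Apply \eqref{eq:overspill} with $u=(g^mg'^m)^{k+2}$ in place of $g^m$. For small infinite $m$, the segment $[1,uv]$ is increasing and begins with $2k+4$ blocks of alternating colours. The segment $[1,v']$ can overlap only the first block. So $[v',uv]$ has more than $k$ colour changes, contrary to Lemma \ref{lem:colour}.

Thus all the germs $\ee_g$, if there are any, have one colour $c'$. By the second paragraph, $J=I\setminus\{c,c'\}$ is as required.
\end{proof}

Replace $\mathcal R$ by the set of its germs with colours in $J$ that lie in one $z_J$--class. This set still contains partners of all colours in $J$, and $|J|\ge3$.

\subsection{From germs to rays}

\begin{lem}\label{lem:pair}
For distinct $i,j\in J$, there is an admissible pair of rays $(\alpha,\beta)$, whose arms have colours $i$ and $j$, such that $z_{ij}=\zip(\alpha,\beta)$.
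\end{lem}

\begin{proof}
Choose $l\in J\setminus\{i,j\}$. In $\mathcal R$, choose $\dd$ of colour $i$, a $j$--partner $\ee$ of $\dd$, and $l$--partners $\dd',\ee'$ of $\dd,\ee$. Represent the four germs by internal ascending paths from $1$ of the same small infinite length. These are given by a sequence of quadruples of standard paths. Write $\alpha_n,\beta_n$ for the terms corresponding to $\dd,\ee$.

\emph{Passing to a subsequence.} For an infinite set $N\subset\N$, each non-standard $\nu\in N^*$ gives four internal paths, with germs $\dd_\nu,\ee_\nu,\dd'_\nu,\ee'_\nu$. We can choose $N$ so that, for every $\nu$, these paths have infinite length, the same colours and the same equivalences as the original ones, and satisfy the conclusion of Lemma \ref{lem:free}.

Indeed, each colour and each equivalence is witnessed by a standard constant. The conclusion of Lemma \ref{lem:free} says that for each standard $C$ there is a standard $L$ such that no $g\ne1$ with $|g|_x\le C$ moves each of the first $L$ vertices of the path by at most $C$ in $d_{z_J}$. So there are countably many conditions on $n$, each defining a set in the ultrafilter. Take $N$ to be contained in each of these sets up to finitely many elements.

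For each $C,L$ and each subset of the four paths, consider the following relation on $m,n\in N$: some element of $G$ moves the chosen paths of index $n$ to within $d_x$--distance $C$ of those of index $m$ on $[0,L]$. By Ramsey's theorem and a diagonal argument, we may assume that each of these relations holds either for all large $m\ne n$ or for none. By overspill, the $\dd_\nu$ then lie either in one $K$--orbit or in pairwise distinct $K$--orbits. The same is true of the other three families.

\emph{The $\dd_\nu$ and the $\ee_\nu$ do not both lie in distinct orbits.} Suppose they do. Let $N'\subset N$ be infinite with infinite complement, and put $\mathcal B=\{(\alpha_n,\beta_n):n\in N'\}$. Colours give (B1). The orbits are distinct and the stabilizers are trivial, which gives (B2). The ends of a chain are $z_{ij}$--equivalent, so \eqref{eq:chain} and Lemma \ref{lem:colour} give (B3). Thus $\zip(\mathcal B)$ is hyperbolic, and $z_{ij}\preceq\zip(\mathcal B)\prec x$. For non-standard $\nu\in(N\setminus N')^*$, the germs $\dd_\nu,\ee_\nu$ are not root germs of a copy for $\mathcal B$. By Lemma \ref{lem:zip}, $\zip(\mathcal B)\ne z_{ij}$. This contradicts (F1). The same argument applies to the pairs $(\dd,\dd')$ and $(\ee,\ee')$.

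\emph{The pairs $(\dd_\nu,\ee_\nu)$ lie in one orbit.} Suppose that the $\ee_\nu$ lie in distinct orbits. Then the $\dd_\nu$ lie in one orbit, and so do the $\ee'_\nu$. Take $\mu\ne\nu$ and $g\in K$ with $g\dd_\mu=\dd_\nu$. The germ $g\ee'_\mu$ is in both the $K$--orbit and the $z_J$--class of $\ee'_\nu$, so it equals $\ee'_\nu$. Hence the distinct germs $g\ee_\mu$ and $\ee_\nu$ are equivalent for both $z_{ij}$ and $z_{jl}$. This contradicts disjointness.

So the $\ee_\nu$ lie in one orbit, and by symmetry so do the $\dd_\nu$. If $g\dd_\mu=\dd_\nu$, then $g\ee_\mu$ is in both the orbit and the class of $\ee_\nu$, so it equals $\ee_\nu$.

\emph{The limit.} It follows that there is $C$ such that, for each $L$ and all large $m,n\in N$, some $g_{mn}\in G$ moves $(\alpha_n,\beta_n)$ to within $C$ of $(\alpha_m,\beta_m)$ on $[0,L]$. For some $L_0$ and all large $n$, only the identity moves $\alpha_n|_{[0,L_0]}$ by at most $3C$. So $g_{mn}$ does not depend on $L\ge L_0$, and $g_{rm}g_{mn}=g_{rn}$.

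Fix a large $r$. For each $L$, the pairs $g_{rn}(\alpha_n,\beta_n)$ are eventually within $C$ of each other on $[0,L]$. A diagonal choice gives rays $(\alpha,\beta)$ which, on each $[0,L]$, are within $C$ of these pairs for all large $n$. Their arms have colours $i$ and $j$, their root germs have trivial stabilizers, and $d_{z_{ij}}(\alpha(a),\beta(a))$ is bounded. As above, $(\alpha,\beta)$ is admissible and $z_{ij}\preceq\zip(\alpha,\beta)\prec x$. By (F1), $z_{ij}=\zip(\alpha,\beta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Write $z_{ij}=\zip(\alpha_{ij},\alpha_{ji})$, where $\alpha_{ij}$ has colour $i$. By Lemma \ref{lem:zip}, a pair of partners in $\mathcal R$ with colours $i,j$ is a $K$--translate of the pair of root germs of $(\alpha_{ij},\alpha_{ji})$. So the germs of colour $i$ in $\mathcal R$ lie in one $K$--orbit. By Lemma \ref{lem:free}, there is only one such germ, $\dd_i$.

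Thus $(\dd_i,\dd_j)$ is the pair of root germs of $g_{ij}(\alpha_{ij},\alpha_{ji})$, for some $g_{ij}=g_{ji}\in K$. By Lemma \ref{lem:standard}, $g_{ij}^{-1}g_{il}\in G$. Hence all the $g_{ij}$ lie in one coset $gG$, and the ray $\xi_i=g^{-1}g_{ij}\alpha_{ij}$ does not depend on $j$. We have $z_{ij}=\zip(\xi_i,\xi_j)$. The bouquet $(\xi_i)_{i\in J}$ satisfies (B1) because of its colours, (B2) by Lemma \ref{lem:free}, and (B3) by \eqref{eq:chain} and Lemma \ref{lem:colour}. It is separated by (F4).
\end{proof}

\end{document}
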